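\documentclass[a4paper, 11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\lp}{\Lambda}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}

\begin{document}

\title{Simply connected Besse manifolds are Zoll}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Berger's conjecture: if all geodesics of a closed simply connected Riemannian manifold are closed, then the prime ones have equal length. This was known for spheres. Our proof covers all cohomology types at once and applies to reversible Finsler metrics. It rests on two topological results. The first determines the mod $2$ cohomology of the based loop space, equivariant with respect to the reversal of loops. The second describes how classes on the free loop space restrict to doubly covered loops.
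\end{abstract}

\maketitle

\tableofcontents

A closed connected Riemannian manifold is called a \emph{Besse manifold} if each of its geodesics is closed. We call it \emph{Zoll} if, in addition, its prime geodesics (those which are not iterates) all have one length. The compact rank one symmetric spaces are Zoll, and spheres carry large families of further Zoll metrics. The standard reference is \cite{Be}. The same definitions make sense for Finsler metrics.

Two general facts are classical. By Wadsley \cite{Wa}, the geodesic flow of a Besse manifold is periodic. By Bott, Samelson and McCleary (see \cite[Thm.~7.37]{Be} and \cite{McC}), a simply connected Besse manifold has the cohomology ring of a sphere, of a complex or quaternionic projective space, or of the Cayley plane.

Berger conjectured that simply connected Besse manifolds are Zoll. Gromoll and Grove \cite{GG} proved this for $\sphere^2$, and Frauenfelder, Lange and Suhr \cite{FLS} extended their result to reversible Finsler metrics on $\sphere^2$. Radeschi and Wilking \cite{RW} settled the case of topological spheres of dimension at least four. After partial results of Olsen \cite{Ol}, the three-dimensional case was recently solved by Dittmer \cite{Di}. The projective types remained open. We prove the conjecture in full.

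\begin{theorem}\label{T:main}
Let $M$ be a closed simply connected manifold with a Riemannian metric, or more generally a reversible Finsler metric, all of whose geodesics are closed. Then all prime geodesics have the same length.
\end{theorem}

In dimension two we quote \cite{GG,FLS}. In all other dimensions the proof is independent of the known cases. Reversibility cannot be dropped, as Katok's metrics with rational parameters show \cite{Zi}. Without simple connectivity, the lengths are governed by the fundamental group.

\begin{corollary}\label{C:pi1}
Let $M$ be a Riemannian or reversible Finsler Besse manifold of dimension at least two. Then $\pi_1(M)$ is finite, and there is $L>0$ such that a prime closed geodesic has length $L/k$, where $k$ is the order of its class in $\pi_1(M)$.
\end{corollary}

Gromoll and Grove also showed that the geodesics of a Besse $2$-sphere are simple. We make no such claim in higher dimensions.

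Theorem \ref{T:main} is derived from two results which involve no metric. All homology and cohomology is taken with coefficients in $\ZZ_2=\ZZ/2$. Let $\lp$ be the free loop space of $M$, let $\Omega\subset\lp$ be the space of loops based at a point $p$, and let $*\in\Omega$ be the constant loop. The involutions
\[
(\rho\gamma)(s)=\gamma(-s),\qquad (\tau\gamma)(s)=\gamma(s+\tfrac12),\qquad \sigma=\tau\rho
\]
of $\lp$ form, with the identity, a Klein four-group $V$. We write $h^*$ for Borel cohomology with respect to the reversal $\rho$. It is a module over $h^*(\mathrm{pt})=\ZZ_2[w]$, where $\deg w=1$.

\begin{theorem}\label{T:reversal}
Let $M$ be a closed connected manifold of dimension $n\geq2$.
\begin{enumerate}
\item The module $h^*(\Omega,*)$ is annihilated by $w^n$.
\item Suppose that $M$ is simply connected and $H^*(M)=\ZZ_2[x]/(x^{m+1})$ with $\deg x=d$. Put $r=n+d-2$ and $\lambda_k=kr-(n-1)$. Then
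\[
h^*(\Omega,*)=\bigoplus_{k\geq1}\ZZ_2[w]/(w^n)\cdot\omega_k,\qquad \deg\omega_k=\lambda_k .
\]
\end{enumerate}
\end{theorem}

Let $\delta\colon\lp\to\lp$, $(\delta\gamma)(s)=\gamma(2s)$, be the doubling map. It is $V$-equivariant if on the source $\tau$ acts trivially and $\rho,\sigma$ act by reversal. The $V$-equivariant cohomology of the source is then $h^*(\lp)[y]$, where $y\in H^1(BV)$ is the character with kernel $\scal{\sigma}$.

\begin{theorem}\label{T:doubling}
Let $M$ be as in Theorem \ref{T:reversal}(2), and let $k\geq1$. Suppose that $\alpha\in H_V^{\lambda_{2k}}(\lp,M)$ has nonzero image in $H^{\lambda_{2k}}(\Omega)$, and write
\[
(\delta^*\alpha)|_\Omega=\sum_i\beta_i\,y^{\lambda_{2k}-i},\qquad \beta_i\in h^i(\Omega,*).
\]
If $\beta_i=0$ for all $i<\lambda_k$, then $\beta_{\lambda_k}=\omega_k$.
\end{theorem}

To apply these results, scale a Besse metric so that its geodesic flow has least period $1$. Roughly speaking, a length $t$ is a \emph{$k$-cut} if the cohomology of $\lp$ above the level $t$ starts with $\omega_k$. The proof of Theorem \ref{T:main} has three ingredients.
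\begin{enumerate}
\item \emph{Regular levels}: there is an integer $K\geq1$ such that, for all integers $j\geq1$ and small $\epsilon$, the length $j-\epsilon$ is a $jK$-cut and $j+\epsilon$ is a $(jK+1)$-cut.
\item \emph{Halving}: if $2t$ is a $2k$-cut, then $t$ is a $k$-cut.
\item \emph{Rigidity}: a closed geodesic of index $\lambda_k$ has length at most $k/K$, and equality forces $k/K$ to be an integer.
\end{enumerate}
Halving once shows that $K$ is odd. Then $jK+1$ is a power of two for infinitely many $j$, and repeated halving gives $K=1$. This leaves no room for short geodesics.

Attacking the conjecture through Morse theory on $\lp$ goes back to \cite{Ol,RW}, where rational $\sphere^1$-equivariant perfectness plays the central role. We do not need perfectness, but we do use Wilking's index parity theorem \cite{Wi}, and our index estimates are variants of those in \cite{Bo,BTZ,RW}. Classes in the degrees $\lambda_k$ were related to maximal index growth by Goresky and Hingston \cite{GH}. The group $V$, mod $2$ coefficients and the comparison of a sublevel set with its double also appear in the recent preprints \cite{OAI,CDZ} on the existence of infinitely many closed geodesics. There the equivariant cohomology of $\lp$ is computed from the symmetric metric. No result of these preprints is used here.

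Section \ref{S:loops} fixes notation, and Section \ref{S:index} contains the index estimates, including Rigidity. Theorems \ref{T:reversal} and \ref{T:doubling} are proved in Sections \ref{S:reversal} and \ref{S:doubling}, which can be read independently of Section \ref{S:index}. Section \ref{S:cuts} treats Regular levels and Halving, and Section \ref{S:proof} concludes. The appendix contains a proof of index parity that covers the Finsler case.

\section{Loop spaces, and Morse theory}\label{S:loops}

Let $M$ be a closed connected $n$-manifold with a reversible Finsler metric $F$. We take $\lp$ to be the space of $H^1$-maps $\RR/\ZZ\to M$, and identify $M$ with the constant loops. The energy $E(\gamma)=\int_0^1F(\gamma')^2$ is invariant under $V$. This is the point where reversibility enters. We use the following notation.
\begin{itemize}
\item $\lp^t=\{E\leq t^2\}$ and $\Omega^t=\Omega\cap\lp^t$ for $0\leq t\leq\infty$. Thus $\lp^0=M$, $\Omega^0=*$ and $\delta(\lp^t)\subset\lp^{2t}$.
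\item $\bar\gamma$ is the reverse of a path $\gamma$, and $\gamma_1\cdot\gamma_2$ is the concatenation in which each path takes half of the time.
\item $\ind_\Omega(c)$ and $\nul_\Omega(c)$ are the index and nullity of a geodesic segment $c$ with fixed endpoints.
\item $\ind(c)$ is the index in $\lp$ of a closed geodesic $c$, and $c^q$ is its $q$-th iterate.
\end{itemize}
Geodesics are always nonconstant. A geodesic loop may have a corner at its base point.

\subsection{Equivariant cohomology}
For a pair $(X,A)$ with an involution, ordinary and Borel cohomology are related by the Gysin sequence
\begin{equation}\label{E:gysin}
\cdots\to H^i(X,A)\to h^i(X,A)\xrightarrow{\ w\ }h^{i+1}(X,A)\to H^{i+1}(X,A)\to\cdots .
\end{equation}
Let $G$ be a finite $2$-group acting on $(X,A)$. Then $H^i_G(X,A)$ vanishes for all $i<l$ if and only if $H^i(X,A)$ does, and in this case
\begin{equation}\label{E:bottom}
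H^l_G(X,A)=H^l(X,A)^G .
\end{equation}
This follows from the Borel spectral sequence, because every nonzero $\ZZ_2[G]$-module has nonzero invariants.

\subsection{Sublevel sets}
We use the approximation by broken geodesics; see \cite[\S16]{Mi} and, for Finsler metrics, \cite{Ra}. For $t<\infty$ and $N$ large and even, $\lp^t$ deformation retracts onto the compact set $B^t\subset M^N$ of broken geodesics with $N$ equal time steps and energy at most $t^2$. The deformation can be chosen to fix $\gamma(0)$, not to increase the energy, and to commute with $\rho$.

On broken geodesics, $E$ is of class $C^1$. It is smooth near its nonconstant critical points and has the usual index and nullity there. Replacing $E$ by a $C^1$-close invariant smooth function does not change a regular sublevel set up to isotopy, so we treat such sets as smooth manifolds with boundary.

Let $0\leq s<t\leq\infty$ not be lengths of geodesic loops at $p$. We recall two standard facts about the geodesic loops at $p$ with length in $(s,t)$.
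\begin{itemize}
\item If they all satisfy $i_0\leq\ind_\Omega\leq\ind_\Omega+\nul_\Omega\leq i_1$, then $H^i(\Omega^t,\Omega^s)=0$ for $i\notin[i_0,i_1]$.
\item If they have the same length and form nondegenerate critical manifolds $C_\nu$, then $H^*(\Omega^t,\Omega^s)=\bigoplus_\nu H^{*-\ind_\Omega C_\nu}(C_\nu)$.
\end{itemize}
The analogous statements hold for closed geodesics and $\lp$.

\begin{lem}\label{L:fibration}
Let $M$ be simply connected, and suppose that $0<t<\infty$ is not the length of a geodesic loop at any point of $M$.
\begin{enumerate}
\item If $h^i(\Omega,\Omega^t)=0$ for $i<l$, then $h^i(\lp,\lp^t)=0$ for $i<l$, and the restriction $h^l(\lp,\lp^t)\to h^l(\Omega,\Omega^t)$ is an isomorphism.
\item If $h^*(\Omega^t,*)=0$, then $H^*(\lp^t,M)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By assumption, $t^2$ is a regular value of $E$ on each fibre of the evaluation map $\gamma\mapsto\gamma(0)$ on broken geodesics. By Ehresmann's theorem, $B^t\to M$ is a fibre bundle, and its fibre is homotopy equivalent to $\Omega^t$. The Serre spectral sequence of the pair of fibrations $(\lp,B^t)\to M$ gives (1) for ordinary cohomology, and \eqref{E:bottom} converts this into the stated form. In (2), the bundle $B^t\to M$ has acyclic fibre and the constant loops form a section.
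\end{proof}

\begin{lem}\label{L:smith}
If $0<t<\infty$ is not the length of a geodesic loop at $p$, then $h^i(\Omega^t,*)=0$ for all large $i$.
\end{lem}

\begin{proof}
The fixed set of $\rho$ in $\Omega^t$ consists of the loops $\gamma\cdot\bar\gamma$, where $\gamma$ is a path from $p$ of energy at most $t^2/4$. Retracting $\gamma$ along itself shows that this set is contractible. Hence the fixed set $B^\rho$ of the compact manifold $B=B^t\cap\Omega$ is contractible, and
\[
h^i(\Omega^t,*)=h^i(B,B^\rho)=H^i(B/\rho,B^\rho).
\]
The last group vanishes for $i>\dim B$.
\end{proof}

\section{Index estimates}\label{S:index}

In this section $M$ is a simply connected Besse manifold of dimension $n\geq2$. Its geodesic flow $\varphi^t$ on the unit tangent bundle $T^1M$ is a Reeb flow, so its orbits are unit speed geodesics of a suitable Riemannian metric on $T^1M$. Therefore $\varphi^t$ is periodic by \cite{Wa}. We scale the metric so that \emph{the least period of the flow is $1$}. A circle action on a compact manifold has finitely many isotropy groups, so the lengths of closed geodesics lie in $\frac1{q_0}\ZZ$ for some integer $q_0$.

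For rational $t$, the diffeomorphism $\varphi^t$ has finite order and thus preserves a Riemannian metric on $T^1M$. We note three consequences.
\begin{itemize}
\item The fixed set of $\varphi^t$ is a submanifold with tangent spaces $\ker(d\varphi^t-\Id)$. Hence the closed geodesics form nondegenerate critical manifolds in $\lp$, as observed in \cite{Wi}.
\item The Poincar\'e map $P$ of any closed geodesic has finite order.
\item If a closed geodesic of length $t$ has $P=\Id$, then $\varphi^t=\mathrm{id}$, and so $t\in\ZZ$.
\end{itemize}

In a parallel orthonormal frame along a unit speed geodesic $c\colon[0,t]\to M$, the index form on normal fields is
\[
I(X,Y)=\int_0^t\scal{X',Y'}-\scal{\mathcal RX,Y},\qquad X,Y\colon[0,t]\to\RR^{n-1},
\]
with $\mathcal R$ symmetric. In the Finsler case one uses the inner products $g_{c'}$ along $c$. We call a field along a closed geodesic \emph{periodic} if its values at the two ends agree as tangent vectors of $M$.

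\subsection{Conjugate points}
Since $d\varphi^1=\Id$, all normal Jacobi fields have period $1$. Thus every segment of length $1$ has $\nul_\Omega=n-1$. As the nullity is constant and $T^1M$ is connected, these segments all have the same index. In other words, the number $R\geq n-1$ of conjugate times in $(0,1]$, counted with multiplicity, is the same for all geodesics.

Let $j$ be a positive integer and $c$ a segment of length $t$. Periodicity and the Morse index theorem give
\begin{equation}\label{E:conj}
\begin{aligned}
\ind_\Omega(c)+\nul_\Omega(c)&\leq jR-(n-1) &&\text{if } t<j,\\
\ind_\Omega(c)=jR-(n-1),\quad \nul_\Omega(c)&=n-1 &&\text{if } t=j,\\
\ind_\Omega(c)&\geq jR &&\text{if } t>j.
\end{aligned}
\end{equation}

We also recall why the cohomology of $M$ has one generator, since the argument applies to Finsler metrics. For generic $q$, the geodesics from $p$ to $q$ are nondegenerate. They arise from finitely many by adding full periods, and each period raises the index by $R$. So the Betti numbers of $\Omega$ are bounded. McCleary \cite{McC} proved that a simply connected finite complex whose mod $2$ cohomology algebra needs two or more generators has unbounded mod $2$ loop space Betti numbers. Consequently
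\[
H^*(M)=\ZZ_2[x]/(x^{m+1}),\qquad \deg x=d\geq2,\qquad n=md,
\]
and Theorems \ref{T:reversal} and \ref{T:doubling} apply to $M$.

\begin{prop}[Rigidity]\label{P:rigidity}
Every closed geodesic $c$ of length $t$ satisfies
\[
\ind(c)+n-1\geq tR .
\]
If equality holds, then $t$ is an integer.
\end{prop}

\begin{proof}
Choose $q\geq2$ with $qt\in\ZZ$. A normal Jacobi field along $c^q$ vanishes at time $0$ if and only if it vanishes at time $qt$. Hence the times in $[(q-1)t,qt)$ conjugate to $0$ are those conjugate to $qt$. The index theorem, applied backwards to the last copy of $c$, shows that there are $\ind_\Omega(c)+\nul_\Omega(c)$ of them. By \eqref{E:conj},
\[
qtR-(n-1)=\ind_\Omega(c^{q-1})+\ind_\Omega(c)+\nul_\Omega(c).
\]
For normal fields along $c^{q-1}$, vanishing at the $q-2$ interior multiples of $t$ is a condition of codimension $(q-2)(n-1)$. Therefore
\[
\ind_\Omega(c^{q-1})\leq(q-1)\ind_\Omega(c)+(q-2)(n-1).
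\]
It follows that
\[
qtR\leq q\ind_\Omega(c)+(q-1)(n-1)+\nul_\Omega(c)\leq q\,(\ind(c)+n-1).
\]

If equality holds, then $\ind_\Omega(c)=\ind(c)$ and $\nul_\Omega(c)=n-1$. Let $\mathcal N$ be a maximal $I$-negative space of fields vanishing at both ends. It is also maximal among periodic fields, so $I\geq0$ on its $I$-orthogonal complement $\mathcal N^\perp$ in the periodic fields.

Any normal Jacobi field $X$ with $X(0)=0$ vanishes at $t$. Thus $X\in\mathcal N^\perp$ and $I(X,X)=0$. By the Cauchy--Schwarz inequality, $X$ lies in the kernel of $I$ on periodic fields, so $X'$ is periodic too. This shows that the symplectic map $P$ fixes a Lagrangian subspace pointwise, whence $(P-\Id)^2=0$. Since $P$ has finite order, $P=\Id$ and $t\in\ZZ$.
\end{proof}

\begin{lem}\label{L:double-index}
Every closed geodesic satisfies $\ind(c^2)\leq2\ind(c)+n-1$.
\end{lem}

\begin{proof}
The periodic fields along $c^2$ split $I$-orthogonally into the periodic and the antiperiodic fields along $c$. The antiperiodic fields contain those vanishing at both ends as a subspace of codimension $n-1$. So the index on antiperiodic fields is at most $\ind_\Omega(c)+n-1\leq\ind(c)+n-1$.
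\end{proof}

\subsection{The lowest index}
All closed geodesics satisfy
\begin{equation}\label{E:parity}
\ind(c)\equiv n-1\pmod 2 .
\end{equation}
For Riemannian metrics this is due to Wilking \cite{Wi}. A proof is given in Appendix \ref{A:parity}.

\begin{lem}\label{L:lowest}
Let $0\leq s<t\leq\infty$ not be lengths of closed geodesics, and suppose that some closed geodesic has length in $(s,t)$. Then the least index of such a geodesic is the least degree in which $H^*(\lp^t,\lp^s)$ is nonzero.
\end{lem}

\begin{proof}
Let $\iota$ be the least index. Then $H_i(\lp^t,\lp^s)=0$ for $i<\iota$. By Proposition \ref{P:rigidity} there is a largest $\ell\in(s,t)$ which is the length of a closed geodesic of index $\iota$. For small $\epsilon>0$ we have $H_\iota(\lp^{\ell+\epsilon},\lp^{\ell-\epsilon})\neq0$.

By \eqref{E:parity}, the closed geodesics with length in $(\ell,t)$ have index at least $\iota+2$. Thus $H_{\iota+1}(\lp^t,\lp^{\ell+\epsilon})=0$, and so $H_\iota(\lp^t,\lp^{\ell-\epsilon})\neq0$. Finally, $H_\iota(\lp^t,\lp^s)$ maps onto this group because $H_{\iota-1}(\lp^{\ell-\epsilon},\lp^s)=0$.
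\end{proof}

\section{Reversal of based loops}\label{S:reversal}

In this section we prove Theorem \ref{T:reversal}, together with a chain-level version of it that is needed for Theorem \ref{T:doubling}.

\subsection{The annihilator}

\begin{proof}[Proof of Theorem \ref{T:reversal}(1)]
Let $\Pi$ be the space of $H^1$-paths starting at $p$, and let $e\colon\Pi\times\Pi\to M\times M$ record the two endpoints. Let $\rho$ act on both products by exchanging the factors. Then $\Pi\times\Pi$ contracts equivariantly to a fixed point, so $h^*(\Pi\times\Pi)=\ZZ_2[w]$. If $\Delta\subset M\times M$ is the diagonal, the map $(\gamma_1,\gamma_2)\mapsto\gamma_1\cdot\bar\gamma_2$ identifies $Z=e^{-1}(\Delta)$ equivariantly with $\Omega$.

Let $U\in h^n(M\times M,M\times M\setminus\Delta)$ be the equivariant Thom class. The involution acts by $-\Id$ on the normal bundle of $\Delta$, so $U$ restricts to $w^n$ at $(p,p)$. Therefore $e^*U$ has image $w^n$ in $h^n(\Pi\times\Pi)$.

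Let $\mathcal U\subset\Pi\times\Pi$ be the set of pairs whose endpoints are closer than the injectivity radius of an auxiliary Riemannian metric. Joining the endpoints by the short geodesic defines an equivariant map $\mathcal U\to\Omega$. Its restriction to $Z=\Omega$ is equivariantly homotopic to the identity. Hence every $\beta\in h^*(\Omega)$ extends to a class $\tilde\beta\in h^*(\mathcal U)$.

By excision,
\[
\tilde\beta\cup e^*U\in h^*(\mathcal U,\mathcal U\setminus Z)=h^*(\Pi\times\Pi,\Pi\times\Pi\setminus Z).
\]
The image of this class in $h^*(\Pi\times\Pi)=\ZZ_2[w]$ restricts to $w^n\beta$ on $Z$. So $w^n\beta$ is a polynomial in $w$. If $\beta$ vanishes at the fixed point $*$, this polynomial is zero.
\end{proof}

\subsection{Truncated polynomial cohomology}
For the rest of this section and in the next one, $M$ is as in Theorem \ref{T:reversal}(2). Note that $d\geq2$, that
\[
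0<\lambda_1<r<\lambda_2<2r<\cdots,
\]
and that $\lambda_{2k}=2\lambda_k+n-1=kr+\lambda_k$. The following computation is well known.

\begin{lem}\label{L:pontryagin}
The Pontryagin ring $H_*(\Omega)$ has a basis consisting of classes $\theta^k$ of degree $kr$, for $k\geq0$, and classes $a_k$ of degree $\lambda_k$, for $k\geq1$. Moreover $\theta^ka_k=a_{2k}$.
\end{lem}

\begin{proof}
The cobar construction \cite{Ad} gives a spectral sequence of algebras from $\mathrm{Ext}_{H^*(M)}(\ZZ_2,\ZZ_2)$ to $H_*(\Omega)$. For $m\geq2$ this Ext algebra is $\ZZ_2[a,\theta]/(a^2)$. Here $a\in\mathrm{Ext}^1$ has total degree $d-1=\lambda_1$, and $\theta\in\mathrm{Ext}^2$ has total degree $(m+1)d-2=r$. For $m=1$ the Ext algebra is $\ZZ_2[a]$, and we put $\theta=a^2$.

In both cases the total degree increases strictly with the Ext degree. Differentials raise the Ext degree and lower the total degree, so they vanish. Put $a_k=a\theta^{k-1}$. The product $\theta^ka_k$ is nonzero in the associated graded algebra, so it is the nonzero class of degree $\lambda_{2k}$.
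\end{proof}

\begin{proof}[Proof of Theorem \ref{T:reversal}(2)]
By \eqref{E:gysin}, the graded module $h^*(\Omega,*)$ is finite dimensional in each degree. By part (1), it is a direct sum of cyclic modules $\ZZ_2[w]/(w^l)$ with $l\leq n$. Again by \eqref{E:gysin}, such a summand generated in degree $i$ contributes two basis elements to $H^*(\Omega,*)$, of degrees $i$ and $i+l-1$.

Thus the summands group the degrees $\lambda_1<r<\lambda_2<2r<\cdots$ into pairs whose members differ by at most $n-1$. Since $kr-\lambda_k=n-1$, the degree $\lambda_1$ must be paired with $r$. Inductively, $\lambda_k$ is paired with $kr$, and $l=n$ for every summand.
\end{proof}

In particular, $h^i(\Omega,*)$ has dimension at most one for each $i$, and $\omega_k$ maps to the class in $H^{\lambda_k}(\Omega)$ dual to $a_k$.

For $k\geq1$ let $D_k$ be the complex of free $\ZZ_2[\scal{\rho}]$-modules with one generator in each degree $\lambda_k,\ldots,kr$ and differential $1+\rho$. It is the cellular chain complex of $\sphere^{n-1}$ with the antipodal action, shifted by $\lambda_k$. Let $D_0$ be the trivial module $\ZZ_2$ in degree $0$.

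\begin{prop}\label{P:chains}
There is a $\rho$-equivariant quasi-isomorphism $\bigoplus_{k\geq0}D_k\to C_*(\Omega)$ to the singular chain complex. It sends $D_0$ to the point $*$, and it identifies the Borel cohomology of $D_k$, $k\geq1$, with the summand generated by $\omega_k$.
\end{prop}

\begin{proof}
Let $\tilde C$ be the kernel of $C_*(\Omega)\to C_*(*)$. In the standard complex computing the Borel homology of $\tilde C$, a cycle of degree $q$ is a sequence $(c_l)_{l\leq q}$ with $c_l\in\tilde C_l$ and $\partial c_l=(1+\rho)c_{l-1}$. Omitting the top term of a sequence is a surjective chain map which is dual to multiplication by $w$.

Choose a cycle of degree $kr$ on which $w^{n-1}\omega_k$ is nonzero. Its truncation $(c_l)_{l<\lambda_k}$ is a boundary, because $w^n$ acts as zero. After subtracting a boundary from the original cycle, we may therefore assume that $c_l=0$ for $l<\lambda_k$. The remaining $c_l$ define an equivariant chain map $D_k\to\tilde C$. It pulls back $w^{n-1}\omega_k$ to a nonzero class, hence $\omega_k$ to the generator.

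The resulting map $\bigoplus_{k\geq1}D_k\to\tilde C$ induces an isomorphism in Borel cohomology. By \eqref{E:gysin} it is a quasi-isomorphism.
\end{proof}

\section{Doubling}\label{S:doubling}

This section is devoted to Theorem \ref{T:doubling}.

\subsection{Idea behind the proof}
We pull $\alpha$ back to the space $\Omega\times\Omega$ of figure eights. The fixed set of $\tau$ is the diagonal, which consists of the doubled loops. The fixed set of $\rho$ is the antidiagonal $\{(\gamma,\bar\gamma)\}$. The loops in the antidiagonal retrace themselves, so they can be contracted in $\lp$, and $\alpha$ vanishes on them. This rigidifies $\alpha$ enough to determine its leading term on the diagonal. Proposition \ref{P:chains} reduces the computation to the case where $\Omega$ is replaced by a sphere.

\subsection{A product of two spheres}
Let $u,v,y\in H^1(BV)$ be the characters with kernels $\scal{\tau}$, $\scal{\rho}$ and $\scal{\sigma}$ respectively. Then $H^*(BV)=\ZZ_2[u,v]$ and $y=u+v$. Note that $y$ annihilates the equivariant cohomology of any pair or complex induced from $\scal{\sigma}$.

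Let $V$ act on $\RR^n\times\RR^n$ by
\[
\tau(\xi_1,\xi_2)=(\xi_2,\xi_1),\qquad \sigma(\xi_1,\xi_2)=(-\xi_1,-\xi_2),
\]
and consider the invariant subset $T=\sphere^{n-1}\times\sphere^{n-1}$.

\begin{lem}\label{L:spheres}
The following hold in $H_V^*(T)$.
\begin{enumerate}
\item $u^nv^n\cdot1=0$.
\item $y\cdot H_V^*(T)\subset\ZZ_2[u,v]\cdot1$.
\item If $\eta\in H_V^{n-1}(T)$ has nonzero image in $H^{n-1}(T)$, then $y\eta\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $T$ lies in the sphere $\Sigma=\{|\xi_1|^2+|\xi_2|^2=2\}$. The group $V$ acts on $\xi_1+\xi_2$ through the character $u$ and on $\xi_1-\xi_2$ through $v$. Hence $H_V^*(\Sigma)=\ZZ_2[u,v]/(u^nv^n)$, which gives (1).

The hypersurface $T$ divides $\Sigma$ into two halves, which are preserved by $\sigma$ and exchanged by $\tau$. So $y$ annihilates $H_V^*(\Sigma,T)$, and (2) follows from the exact sequence of the pair.

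Suppose that $y\eta=0$. By the Gysin sequence of the double cover defined by $y$, the class $\eta$ is the transfer of a class in $H^{n-1}_{\scal{\sigma}}(T)$. The image of $\eta$ in $H^{n-1}(T)$ is therefore $\zeta+\tau^*\zeta$ for some $\zeta$ that lifts to $\sigma$-equivariant cohomology. In the Borel spectral sequence of $\sigma$, both standard generators $s_1,s_2$ of $H^{n-1}(T)$ transgress to the nonzero element of $H^n(B\scal{\sigma})$. Hence $\zeta\in\{0,s_1+s_2\}$ and $\zeta+\tau^*\zeta=0$. This proves (3).
\end{proof}

\subsection{Figure eights}
The concatenation map $\mu\colon\Omega\times\Omega\to\lp$ is $V$-equivariant for the action
\[
\tau(\gamma_1,\gamma_2)=(\gamma_2,\gamma_1),\quad
\sigma(\gamma_1,\gamma_2)=(\bar\gamma_1,\bar\gamma_2),\quad
\rho(\gamma_1,\gamma_2)=(\bar\gamma_2,\bar\gamma_1).
\]
Define $\Delta_\pm\colon\Omega\to\Omega\times\Omega$ by $\Delta_+(\gamma)=(\gamma,\gamma)$ and $\Delta_-(\gamma)=(\gamma,\bar\gamma)$. On both images $\sigma$ acts by reversal. The element $\tau$ acts trivially on the first image, and $\rho$ acts trivially on the second. We thus obtain two restriction maps
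\[
\Delta_\pm^*\colon H_V^*(\Omega\times\Omega)\to h^*(\Omega)[y],
\]
which fix $y$ and satisfy $\Delta_+^*u=w$ and $\Delta_-^*v=w$. Note that $\mu\circ\Delta_+=\delta|_\Omega$.

\begin{lem}\label{L:antidiagonal}
Every $\alpha\in H_V^*(\lp,M)$ satisfies $\Delta_-^*\mu^*\alpha=0$.
\end{lem}

\begin{proof}
For $s\in[0,1]$ let $\gamma_s$ be the restriction of $\gamma$ to $[\frac s2,1-\frac s2]$, reparametrized linearly. This operation commutes with reversal. Hence $\gamma\mapsto\gamma_s\cdot\overline{\gamma_s}$ is a $V$-equivariant homotopy from $\mu\circ\Delta_-$ to a map with values in $M$.
\end{proof}

The action of $V$ on $\Omega\times\Omega$ extends to the wreath product $\ZZ_2\wr\ZZ_2$, which is generated by $\tau$ and the reversals of the individual factors. The Borel construction for this group is the quadratic construction on the Borel construction of $\Omega$. So a class $\beta\in h^l(\Omega)$ has an external Steenrod square, represented at chain level by $\beta\otimes\beta$ (see \cite[Ch.~VII]{SE}). Let $\PP(\beta)\in H_V^{2l}(\Omega\times\Omega)$ be its restriction to $V$. Then
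\begin{equation}\label{E:steenrod}
\Delta_\pm^*\PP(\beta)=\sum_{j=0}^l\Sq^j(\beta)\,y^{l-j}.
\end{equation}
For $\Delta_+$, this is the definition of the Steenrod squares. The formula for $\Delta_-$ follows by applying the element $(\gamma_1,\gamma_2)\mapsto(\gamma_1,\bar\gamma_2)$ of the wreath product. It carries $\Delta_+$ to $\Delta_-$, conjugates $\tau$ to $\rho$, commutes with $\sigma$, and preserves $\PP(\beta)$.

\begin{proof}[Proof of Theorem \ref{T:doubling}]
\textbf{Step 1.} \emph{There are homogeneous $f_1,\ldots,f_k\in\ZZ_2[u,v]$, with $f_k$ nonzero of degree $n$, such that}
\begin{equation}\label{E:expansion}
y\,\mu^*\alpha=\sum_{i=1}^kf_i\,\PP(\omega_i).
\end{equation}

The shuffle map is natural and commutes with the exchange of factors. By Proposition \ref{P:chains}, it gives a $V$-equivariant quasi-isomorphism
\[
\bigoplus_{i\geq0}D_i\otimes D_i\ \oplus\ \bigoplus_{i<i'}\big(D_i\otimes D_{i'}\oplus D_{i'}\otimes D_i\big)\longrightarrow C_*(\Omega\times\Omega).
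\]
This decomposes $H_V^*(\Omega\times\Omega)$ as a $\ZZ_2[u,v]$-module. The summands with $i<i'$ are induced from $\scal{\sigma}$, so $y$ annihilates their cohomology. For $i\geq1$, the summand $D_i\otimes D_i$ contributes $H_V^{*-2\lambda_i}(T)$. The unit of this ring corresponds to $\PP(\omega_i)$, because $\omega_i$ is the projection to $D_i$ followed by the augmentation.

Let $\alpha_i$ be the component of $\mu^*\alpha$ belonging to $D_i\otimes D_i$. We have $\alpha_0=0$ because $\alpha$ vanishes at the constant loop. For $i>k$ we have $2\lambda_i>\lambda_{2k}$, so $\alpha_i=0$. Now Lemma \ref{L:spheres}(2) gives \eqref{E:expansion}.

The class $\alpha_k$ lies in $H_V^{n-1}(T)$. The homology class $\theta^k\times a_k$ comes from $D_k\otimes D_k$, and $\mu_*(\theta^k\times a_k)=a_{2k}$ by Lemma \ref{L:pontryagin}. By assumption $\alpha$ is nonzero on $a_{2k}$, so $\alpha_k$ has nonzero image in $H^{n-1}(T)$. Lemma \ref{L:spheres}(3) shows that $f_k\neq0$.

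\medskip
\textbf{Step 2.} \emph{We have $f_i\PP(\omega_i)=0$ for $i<k$, and $f_k=v^n$.}

Let $\pi_i\colon h^*(\Omega)[y]\to\ZZ_2[w,y]/(w^n)$ take the coefficient of $\omega_i$ in the decomposition of Theorem \ref{T:reversal}. It annihilates all classes of $h^*(\Omega)$ of degree greater than $ir$. By \eqref{E:steenrod}, we have $\pi_i\Delta_\pm^*\PP(\omega_{i'})=0$ for $i'>i$, while
\[
g_i:=\pi_i\Delta_\pm^*\PP(\omega_i)\equiv y^{\lambda_i}\pmod w .
\]
The homogeneous element $g_i$ is monic in $y$, so it is not a zero divisor.

Let $i\leq k$, and assume inductively that the terms of \eqref{E:expansion} with index less than $i$ vanish. Then
\begin{equation}\label{E:leading}
\pi_i\Delta_\pm^*(y\,\mu^*\alpha)=(\Delta_\pm^*f_i)\,g_i\qquad\text{in }\ZZ_2[w,y]/(w^n).
\end{equation}
For $\Delta_-$ the left side is zero by Lemma \ref{L:antidiagonal}. Hence $v^n$ divides $f_i$.

If $i<k$, the left side is zero for $\Delta_+$ as well, since $\beta_l=0$ for $l<\lambda_k$ and $\lambda_k>ir$. So $u^n$ also divides $f_i$, and $f_i\PP(\omega_i)=0$ by Lemma \ref{L:spheres}(1). This completes the induction. For $i=k$, the polynomial $f_k$ is nonzero, of degree $n$ and divisible by $v^n$. Thus $f_k=v^n$.

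\medskip
\textbf{Step 3.} We have $\Delta_+^*v=y+w$. So \eqref{E:leading} with $i=k$ gives
\[
\pi_k\Big(y\sum_l\beta_l\,y^{\lambda_{2k}-l}\Big)=(y+w)^ng_k\equiv y^{n+\lambda_k}\pmod w .
\]
Modulo $w$, only $\beta_{\lambda_k}$ contributes to the left side. Therefore $\beta_{\lambda_k}=\omega_k$.
\end{proof}

\section{Cuts of the free loop space}\label{S:cuts}

From now on $M$ is a simply connected Besse manifold of dimension $n\geq3$, normalized as in Section \ref{S:index}.

\begin{defn}
Let $k\geq1$. An irrational number $t>0$ is a \emph{$k$-cut} if $h^i(\lp,\lp^t)=0$ for $i<\lambda_k$ and $\omega_k$ lies in the image of the restriction map $h^{\lambda_k}(\lp,\lp^t)\to h^{\lambda_k}(\Omega,*)$.
\end{defn}

Irrationality only serves to avoid the critical values. By \eqref{E:bottom} and Lemma \ref{L:lowest}, a $k$-cut $t$ satisfies
\begin{equation}\label{E:cut-index}
\min\{\ind(c)\mid c\text{ is a closed geodesic of length}>t\}=\lambda_k .
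\end{equation}

\subsection{Regular levels}
Let $\epsilon\in(0,1)$ be irrational and smaller than the length of every geodesic loop in $M$. Let $j$ be a positive integer. By periodicity, a geodesic loop of length $\ell\neq j$ gives rise to one of length $|\ell-j|$. So $j$ is the only length of a geodesic loop in $[j-\epsilon,j+\epsilon]$.

\begin{prop}[Regular levels]\label{P:regular}
There is an integer $K\geq1$ with $R=Kr$. For all $j$ and $\epsilon$ as above, the following hold.
\begin{enumerate}
\item $j-\epsilon$ is a $jK$-cut.
\item $j+\epsilon$ is a $(jK+1)$-cut.
\item If $K=1$, then $H^*(\lp^{1-\epsilon},M)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\lambda=jR-(n-1)$ and $\Omega^\pm=\Omega^{j\pm\epsilon}$. By \eqref{E:conj}, the geodesic loops at $p$ of length $j$ form a nondegenerate critical manifold $\sphere^{n-1}$ of index $\lambda$. So $H^*(\Omega^+,\Omega^-)$ has one generator in each of the degrees $\lambda$ and $\lambda+n-1$. Also by \eqref{E:conj}, we have $H^i(\Omega^-,*)=0$ for $i>\lambda$ and $H^i(\Omega,\Omega^+)=0$ for $i<\lambda+n-1$.

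By Lemma \ref{L:smith}, the groups $h^i(\Omega^\pm,*)$ and $h^i(\Omega^+,\Omega^-)$ vanish for large $i$. The Gysin sequence \eqref{E:gysin} therefore gives
\begin{align}
h^i(\Omega^-,*)&=0\quad\text{for }i>\lambda,\label{E:below}\\
h^*(\Omega^+,\Omega^-)&=\ZZ_2[w]/(w^n)\cdot\eta,\quad\deg\eta=\lambda,\label{E:at}\\
h^i(\Omega,\Omega^+)&=0\quad\text{for }i<\lambda+n-1.\label{E:above}
\end{align}

1) By \eqref{E:above}, the map $h^i(\Omega,\Omega^-)\to h^i(\Omega^+,\Omega^-)$ is injective for $i<\lambda+n-1$ and bijective for $i<\lambda+n-2$. Since $n\geq3$, it follows that $h^i(\Omega,\Omega^-)=0$ for $i<\lambda$, that $h^\lambda(\Omega,\Omega^-)$ is spanned by a lift $\tilde\eta$ of $\eta$, and that $h^{\lambda+1}(\Omega,\Omega^-)$ is spanned by $w\tilde\eta$. Let $\omega\in h^\lambda(\Omega,*)$ be the image of $\tilde\eta$.

By \eqref{E:below}, the map $h^i(\Omega^+,\Omega^-)\to h^i(\Omega^+,*)$ is surjective for $i>\lambda$ and injective for $i>\lambda+1$. Using $n\geq3$ again, we see that $w^{n-1}\omega$ is nonzero on $\Omega^+$. By Theorem \ref{T:reversal}, the only homogeneous elements of $h^*(\Omega,*)$ not annihilated by $w^{n-1}$ are the $\omega_k$. Hence $\omega=\omega_k$ for some $k$, and $\lambda=\lambda_k$, that is, $jR=kr$.

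The case $j=1$ shows that $K=R/r$ is an integer, and then $k=jK$ in general. Lemma \ref{L:fibration}(1) now proves (1).

2) We have just seen that, for $i>\lambda$, the group $h^i(\Omega^+,*)$ is spanned by the restriction of $w^{i-\lambda}\omega_k$. It is nonzero for $i=\lambda+n-1=kr$ and zero for $i>kr$. In particular, $h^i(\Omega,*)\to h^i(\Omega^+,*)$ is surjective for $i\geq kr-1$.

For $i\geq kr$, the group $h^i(\Omega,\Omega^+)$ is therefore the kernel of this map. The kernel is zero for $i=kr$, and it is all of $h^i(\Omega,*)$ for $i>kr$. Together with \eqref{E:above} and Theorem \ref{T:reversal}, this shows that $h^i(\Omega,\Omega^+)=0$ for $i<\lambda_{k+1}$, and that $\omega_{k+1}$ comes from $h^{\lambda_{k+1}}(\Omega,\Omega^+)$. Lemma \ref{L:fibration}(1) gives (2).

3) Let $K=j=1$, so that $\lambda=\lambda_1$ and $\omega=\omega_1$. By the description in 1), the map $h^i(\Omega,\Omega^-)\to h^i(\Omega,*)$ is bijective for $i\leq\lambda$ and injective for $i=\lambda+1$. Hence $h^i(\Omega^-,*)=0$ for $i\leq\lambda$. By \eqref{E:below} the same holds for all $i$, and Lemma \ref{L:fibration}(2) applies.
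\end{proof}

\subsection{Halving}

\begin{prop}[Halving]\label{P:halving}
If $2t$ is a $2k$-cut, then $t$ is a $k$-cut.
\end{prop}

\begin{proof}
Let $c$ be a closed geodesic longer than $t$. By \eqref{E:cut-index} and Lemma \ref{L:double-index},
\[
2\ind(c)+n-1\geq\ind(c^2)\geq\lambda_{2k}=2\lambda_k+n-1 .
\]
Thus $\ind(c)\geq\lambda_k$. It follows that $H^i(\lp,\lp^t)$, and hence $h^i(\lp,\lp^t)$, vanishes for $i<\lambda_k$.

By assumption, the cohomology of $(\lp,\lp^{2t})$ vanishes below degree $\lambda_{2k}$. In that degree it contains a $\rho$-invariant class with nonzero image in $H^{\lambda_{2k}}(\Omega)$. This class is also $\tau$-invariant, because $\tau$ belongs to the circle of reparametrizations, which preserves $E$. By \eqref{E:bottom} it lifts to a class $\alpha\in H_V^{\lambda_{2k}}(\lp,\lp^{2t})$.

Pulling back by $\delta\colon(\lp,\lp^t)\to(\lp,\lp^{2t})$, we obtain
\[
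\delta^*\alpha=\sum_i\tilde\beta_i\,y^{\lambda_{2k}-i},\qquad\tilde\beta_i\in h^i(\lp,\lp^t).
\]
By the first paragraph, $\tilde\beta_i=0$ for $i<\lambda_k$. Theorem \ref{T:doubling}, applied to the image of $\alpha$ in $H_V^*(\lp,M)$, shows that $\tilde\beta_{\lambda_k}$ restricts to $\omega_k$.
\end{proof}

\section{The proof of the Main Theorem}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For $n=2$ the result is contained in \cite{GG,FLS}. Let $n\geq3$, normalize the least period of the geodesic flow to be $1$, and let $K$ be as in Proposition \ref{P:regular}. We first record a consequence of Rigidity.

\medskip
\textbf{Step 1.} \emph{If there are $k$-cuts $t<k/K$ arbitrarily close to $k/K$, then $K$ divides $k$.}

The lengths of closed geodesics form a discrete set. So we can choose the cut $t$ such that no length lies in $(t,k/K)$. By \eqref{E:cut-index}, there is a closed geodesic $c$ of index $\lambda_k$ and length $\ell\geq k/K$. It satisfies
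\[
\ind(c)+n-1=kr=\frac kK\,R\leq\ell R .
\]
By Proposition \ref{P:rigidity}, equality holds and $\ell=k/K$ is an integer.

\medskip
\textbf{Step 2.} \emph{$K$ is odd.}

Suppose that $K=2k$. For all small irrational $\epsilon>0$, the number $1-\epsilon$ is a $2k$-cut by Proposition \ref{P:regular}(1). Hence $(1-\epsilon)/2$ is a $k$-cut by Proposition \ref{P:halving}. These cuts approach $k/K=1/2$ from below, which contradicts Step 1.

\medskip
\textbf{Step 3.} \emph{$K=1$.}

Since $K$ is odd, there are arbitrarily large $i$ for which $j=(2^i-1)/K$ is an integer. Fix $\epsilon<1/K$ as in Proposition \ref{P:regular}. Then $j+\epsilon$ is a $2^i$-cut. Applying Proposition \ref{P:halving} $i$ times, we find that
\[
\frac{j+\epsilon}{2^i}=\frac1K-\frac1{2^i}\Big(\frac1K-\epsilon\Big)
\]
is a $1$-cut. These cuts approach $1/K$ from below, so $K=1$ by Step 1.

\medskip
\textbf{Step 4.} By Proposition \ref{P:regular}(3), we have $H^*(\lp^{1-\epsilon},M)=0$. Lemma \ref{L:lowest} shows that no closed geodesic is shorter than $1-\epsilon$. By the choice of $\epsilon$, none has length in $[1-\epsilon,1)$ either. Since $1$ is a period of every geodesic, all prime geodesics have length $1$.
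\end{proof}

\begin{proof}[Proof of Corollary \ref{C:pi1}]
Let $\tilde M$ be the universal cover. By \cite{Wa}, we may assume that the geodesic flow of $M$ has period $1$. The time one map $\psi$ of the geodesic flow on the connected manifold $T^1\tilde M$ covers the identity of $T^1M$. So it is the differential of a deck transformation of $\tilde M$, and it commutes with the map $\xi\mapsto-\xi$. By reversibility, this map conjugates $\psi$ to $\psi^{-1}$. Hence $\psi^2=\mathrm{id}$.

Thus $\tilde M$ has finite diameter and is a simply connected Besse manifold. In particular, $\pi_1(M)$ is finite. Let $L$ be the common length of the prime geodesics of $\tilde M$, given by Theorem \ref{T:main}. If $c$ is a prime geodesic of $M$ whose class has order $k$, then $c^k$ is the first iterate of $c$ that lifts to a closed geodesic. This lift is prime, so $c$ has length $L/k$.
\end{proof}

\appendix

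\section{Parity of the index}\label{A:parity}

We prove \eqref{E:parity}. The result is Wilking's \cite{Wi}; the argument is included to show that it only involves the linear Jacobi equation.

Let $c$ be a closed geodesic of length $t$. As $M$ is orientable, the periodic normal fields are the maps $X\colon[0,t]\to\RR^{n-1}$ with $X(t)=AX(0)$, for some $A\in\SO(n-1)$. For $s\geq0$ put
\[
I_s(X,Y)=I(X,Y)+s\int_0^t\scal{X,Y}.
\]
For $\xi\in\RR^{2n-2}$, let $X_\xi$ be the solution of $X''+(\mathcal R-s)X=0$ with initial data $\xi$. Define the symplectic map $P_s$ by $P_s\xi=(A^{-1}X_\xi(t),A^{-1}X_\xi'(t))$. Then $P_0=P$ has finite order, and
\[
W_s:=\ker(\Id-P_s)\cong\ker I_s,\qquad \ind(c)=\sum_{s>0}\dim W_s .
\]
We compare the signs of $\chi(s)=\det(\Id-P_s)$ for small and for large $s$.

Let $\varpi$ be the standard symplectic form, and put $\dot P_s=dP_s/ds$. Differentiating the equation for $X_\xi$ with respect to $s$ and integrating by parts gives
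\[
\varpi(\dot P_s\xi,P_s\eta)=\pm\int_0^t\scal{X_\xi,X_\eta},
\]
with a sign depending only on the convention for $\varpi$. In particular, the form $\varpi(\dot P_s\xi,\eta)$ is symmetric and definite on $W_s$. The image of $\Id-P_s$ is the $\varpi$-orthogonal complement of $W_s$. So $\dot P_s$ induces an isomorphism from the kernel of $\Id-P_s$ to its cokernel. It follows that $\chi$ vanishes at $s$ to order exactly $\dim W_s$. Therefore the signs of $\chi$ for small and for large $s>0$ differ by the factor $(-1)^{\ind(c)}$.

For large $s$, we can deform $(\mathcal R,A)$ to $(0,\Id)$ while keeping $I_s$ positive definite, and hence $\chi(s)$ nonzero. So $\chi(s)$ has the sign of $(2-2\cosh(t\sqrt s))^{n-1}$, which is $(-1)^{n-1}$.

For small $s$ we use that $P_0$ has finite order. The space $\RR^{2n-2}$ is the $\varpi$-orthogonal direct sum of $W_0$ and $W'=\operatorname{im}(\Id-P_0)$. Let $Q\colon W_0\to W_0$ be $\dot P_0$ followed by the projection along $W'$. Since $\dim W_0$ is even,
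\[
\chi(s)=\det\big((\Id-P_0)|_{W'}\big)\,\det(Q)\,s^{\dim W_0}+O\big(s^{\dim W_0+1}\big).
\]
The first determinant is positive, because the eigenvalues of $P_0$ on $W'$ lie on the unit circle and differ from $1$. The second is positive, because $\varpi(Q\,\cdot,\cdot)$ is a definite symmetric form on the symplectic space $W_0$. Thus $\chi(s)>0$ for small $s>0$, and $\ind(c)\equiv n-1\pmod2$.

\begin{thebibliography}{99}

\bibitem{Ad} J.~F. Adams, \emph{On the cobar construction}, Proc. Nat. Acad. Sci. U.S.A. \textbf{42} (1956), 409--412.

\bibitem{BTZ} W.~Ballmann, G.~Thorbergsson and W.~Ziller, \emph{Closed geodesics on positively curved manifolds}, Ann. of Math. \textbf{116} (1982), 213--247.

\bibitem{Be} A.~L. Besse, \emph{Manifolds all of whose geodesics are closed}, Ergeb. Math. Grenzgeb. 93, Springer, 1978.

\bibitem{Bo} R.~Bott, \emph{On the iteration of closed geodesics and the Sturm intersection theory}, Comm. Pure Appl. Math. \textbf{9} (1956), 171--206.

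\bibitem{CDZ} Z.~Chen, S.~Deng and H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054.

\bibitem{Di} J.~Dittmer, \emph{The Berger conjecture for three dimensional manifolds}, arXiv:2610.41006.

\bibitem{FLS} U.~Frauenfelder, C.~Lange and S.~Suhr, \emph{A Hamiltonian version of a result of Gromoll and Grove}, Ann. Inst. Fourier \textbf{69} (2019), 409--419.

\bibitem{GH} M.~Goresky and N.~Hingston, \emph{Loop products and closed geodesics}, Duke Math. J. \textbf{150} (2009), 117--209.

\bibitem{GG} D.~Gromoll and K.~Grove, \emph{On metrics on $S^2$ all of whose geodesics are closed}, Invent. Math. \textbf{65} (1981), 175--177.

\bibitem{McC} J.~McCleary, \emph{On the mod $p$ Betti numbers of loop spaces}, Invent. Math. \textbf{87} (1987), 643--654.

\bibitem{Mi} J.~Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

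\bibitem{Ol} J.~Olsen, \emph{Three dimensional manifolds all of whose geodesics are closed}, arXiv:0905.3760.

\bibitem{OAI} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ra} H.-B. Rademacher, \emph{Morse-Theorie und geschlossene Geod\"atische}, Bonner Math. Schriften 229, 1992.

\bibitem{RW} M.~Radeschi and B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. \textbf{210} (2017), 911--962.

\bibitem{SE} N.~E. Steenrod and D.~B.~A. Epstein, \emph{Cohomology operations}, Ann. of Math. Studies 50, Princeton University Press, 1962.

\bibitem{Wa} A.~W. Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. \textbf{10} (1975), 541--549.

\bibitem{Wi} B.~Wilking, \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. \textbf{144} (2001), 281--295.

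\bibitem{Zi} W.~Ziller, \emph{Geometry of the Katok examples}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 135--157.

\end{thebibliography}

\end{document}
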